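\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GG}{GG}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{Green--Griffiths loci of general varieties}
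\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that jet differentials can fail to cut out a proper subvariety on every member of a complete family of varieties of general type and Picard number one. The Green--Griffiths locus is the whole space for the complement of any smooth hypersurface of degree at most $2n$ in $\PP^n$. The same holds for any smooth canonically polarized double cover of $\PP^n$ branched in degree less than $3n$. For each $n\geq 5$, this gives an open set in moduli of simply connected manifolds with stable tangent bundle, none of which is strongly of general type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Bloch, jet differentials have been the main tool for restricting the position of entire curves. Let $X$ be a complex projective manifold and $D$ a simple normal crossing divisor, possibly empty. We write $\Exc(X,D)$ for the smallest Zariski closed subset of $X\setminus D$ containing all non-constant entire curves of $X\setminus D$. The following is expected (see \cite{GG80} and \cite{Lan86}).

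\begin{conjecture}\label{conj}
If $K_X+D$ is big, then $\Exc(X,D)\neq X\setminus D$.
\end{conjecture}

Guo, Hou and Xie have very recently proved this for surfaces \cite{GHX26}. It remains open in higher dimension.

Entire curves are solutions of all jet differentials vanishing on an ample divisor (\cite{GG80}, \cite{SY97}, \cite{Dem97}, \cite{DL01}). Such differentials exist as soon as $K_X+D$ is big (\cite{Dem11}, \cite{CDDR}). The points over which they have a common non-constant solution, at every order, form the \emph{Green--Griffiths locus} $\GG(X,D)$, so that
$$
\Exc(X,D)\subset \GG(X,D).
$$
Lang \cite{Lan86} raised the question of comparing these two sets, and reported an example of Green in which they differ. Diverio and Rousseau \cite{DR15} showed that $\GG(X)=X$ whenever $X$ carries a foliation whose canonical bundle is not big. They also proved this for compact quotients of bounded symmetric domains of higher rank.

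\bigskip

The known examples have a special geometry, and one may hope that the phenomenon does not occur on general varieties. Fermat hypersurfaces illustrate this. They are dominated by products of curves, which forces $\GG(X)=X$. Yet in large degree a general deformation satisfies $\GG(X)\neq X$ (\cite{DMR10}, \cite{Siu15}, \cite{Bro17}, \cite{BK24}). Similar results hold for complements of general hypersurfaces (\cite{Dar16}, \cite{BD19}), and much work has gone into lowering the degree bounds. The following question, which is the generic form of Lang's, underlies this line of research. As far as we know, it has remained open.

\begin{question}\label{quest}
\leavevmode
\begin{enumerate}
\item Let $D\subset\PP^n$ be a general hypersurface of degree $d\geq n+2$. Is $\GG(\PP^n,D)$ a proper subset of $\PP^n\setminus D$?
\item Let $X$ be a simply connected manifold with ample canonical bundle and Picard number one, very general among its deformations. Is $\GG(X)\neq X$? Is $X$ strongly of general type in the sense of Demailly \cite{Dem15}?
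\end{enumerate}
\end{question}

Recall that the last condition was introduced in \cite{Dem15} as a sufficient condition for Conjecture \ref{conj}, related to semistability of the tangent bundle.

We answer all these questions in the negative. Our first result is a vanishing theorem which is valid for every pair, and for jet differentials of every order.

\begin{thma}
Let $n=\dim X$. Let $f:\PP^1\to X$ be a non-constant morphism whose image is not contained in $D$, and assume that
$$
\deg f^*(K_X+D)<n .
$$
Then every logarithmic jet differential on $(X,D)$ vanishing on an ample divisor vanishes identically along $f$.
\end{thma}

No condition is put on the number of points of $f^{-1}(D)$, so the curve $\PP^1\setminus f^{-1}(D)$ is usually hyperbolic. The bound is optimal in every dimension (Example \ref{wronskian}). In projective space, we obtain the following.

\begin{thmb}
Let $D\subset\PP^n$ be any simple normal crossing divisor of degree $d$, with $n+2\leq d\leq 2n$. Then every logarithmic jet differential vanishing on an ample divisor vanishes along all lines not contained in $D$. In particular,
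$$
\GG(\PP^n,D)=\PP^n\setminus D .
$$
\end{thmb}

Thus no improvement in the construction of jet differentials can make their base locus project onto a proper subset below the degree $2n+1$. This also limits the logarithmic version of the method of Riedl and Yang \cite{RY22}, which deduces hyperbolicity from such a statement in about twice the dimension. For $n=2$, Theorem B and \cite[Theorem 1.2]{GHX26} show that $\Exc\neq\GG$ for the complement of every smooth plane quartic.

The compact examples are cyclic covers.

\begin{thmc}
Let $n,r\geq 2$. Let $X\to\PP^n$ be a cyclic cover of degree $r$, branched along any smooth hypersurface of degree $d$. Assume that $K_X$ is ample and that
$$
d\leq 2n+\Big\lfloor \frac{n-1}{r-1}\Big\rfloor .
$$
Then $\GG(X)=X$, and $X$ is not strongly of general type.
\end{thmc}

Double covers remain double covers under small deformations. This leads to the answer to the second part of Question \ref{quest}.

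\begin{thmd}
For every $n\geq 5$, there is a projective manifold $X$ of dimension $n$ such that $X$ and all its small deformations $X'$ have the following properties:
\begin{enumerate}
\item $X'$ is simply connected, $\Pic(X')\cong\Z$, $K_{X'}$ is ample and $T_{X'}$ is stable;
\item $\GG(X')=X'$, and $X'$ is not strongly of general type.
\end{enumerate}
One can take any smooth double cover of $\PP^n$ branched in even degree $d$, with $2n+4\leq d\leq 3n-1$.
\end{thmd}

These theorems neither prove nor contradict Conjecture \ref{conj}. They also leave open the analogue of Question \ref{quest} for general smooth hypersurfaces of $\PP^{n+1}$ of small degree.

\bigskip

The proofs rest on one observation: if a map from a \emph{fixed} curve moves in an algebraic family, then it is a solution of all jet differentials vanishing on an ample divisor. This is the mechanism found in \cite{DR15} for products and foliations, and we give the logarithmic version that we need in Section \ref{sec:jets}. What is new is that such families exist for numerical reasons, with no special hypothesis on the variety.

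In Section \ref{sec:log}, we produce them from Mori's estimate for the dimension of a space of morphisms, and we prove Theorems A and B. In Section \ref{sec:cyclic}, we produce them from lines with many tangencies to the branch divisor, and we prove Theorem C. Such lines are classically used to cover Calabi--Yau double spaces by elliptic curves (see \cite{Voi03}). Theorem D is proved in Section \ref{sec:double}.

\section{Jet differentials}\label{sec:jets}

In this section we fix the notation and establish the vanishing criterion used in the rest of the paper.

\subsection{Preliminaries on jets}

We refer to \cite{Dem97} and \cite{DL01} for details. Let $(z_1,\dots,z_n)$ be local coordinates on $X$ in which $D=\{z_1\cdots z_l=0\}$. A local section of the vector bundle $E_{k,m}\Omega_X(\log D)$ is a polynomial, with holomorphic coefficients, in the symbols
$$
d^j\log z_i\quad (i\leq l),\qquad d^jz_i\quad (i>l),\qquad 1\leq j\leq k.
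$$
It is required to be homogeneous of weight $m$, where $d^j$ has weight $j$. If $g$ is a holomorphic map from a disc with coordinate $u$ to $X\setminus D$, we evaluate such a section $P$ along $g$ by replacing $d^j$ with $\partial_u^j$. The result is denoted by $P(g)$.

\begin{definition}
A \emph{negative jet differential} is a global section of
$$
E_{k,m}\Omega_X(\log D)\otimes A^{-1}
$$
for some $k,m\geq 1$ and some ample line bundle $A$. It \emph{vanishes along} a map $g$ from a Riemann surface to $X$ if $P(g)=0$ in every local coordinate outside $g^{-1}(D)$.
\end{definition}

\begin{definition}
Let $\GG_k(X,D)$ be the set of points of $X\setminus D$ at which some non-constant $k$-jet is annihilated by all negative jet differentials of order at most $k$. We put
$$
\GG(X,D)=\bigcap_{k\geq 1}\GG_k(X,D),
$$
and we omit $D$ when it is empty.
\end{definition}

\begin{remark}\label{closed}
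Modulo rescaling of the parameter, non-constant $k$-jets form a bundle of weighted projective spaces over $X\setminus D$. Hence the sets $\GG_k(X,D)$ and $\GG(X,D)$ are Zariski closed in $X\setminus D$. If all negative jet differentials vanish along an immersed germ of curve centred at $x\in X\setminus D$, then $x\in\GG(X,D)$.
\end{remark}

\subsection{Vanishing along families of curves}

We start with a family of discs parametrized by a compact curve.

\begin{lemma}\label{discs}
Let $\Gamma$ be a smooth connected projective curve, $\Sigma\subset\Gamma$ a finite set and $U$ a disc. Let $\Phi:\Gamma\times U\to X$ be a holomorphic map with $\Phi^{-1}(D)\subset\Sigma\times U$. Assume that $\Phi(\cdot,u)$ is non-constant for each $u\in U$. Then every negative jet differential vanishes along $\Phi(t,\cdot)$, for all $t\notin\Sigma$.
\end{lemma}

\begin{proof}
Let $P$ be a section of $E_{k,m}\Omega_X(\log D)\otimes A^{-1}$, and let $u$ be any coordinate on $U$. Evaluating $P$ along the discs $\Phi(t,\cdot)$ gives a holomorphic section $\sigma$ of $\Phi^*A^{-1}$ over $(\Gamma\setminus\Sigma)\times U$.

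We claim that $\sigma$ extends holomorphically to $\Gamma\times U$. Take $(t_0,u_0)\in\Sigma\times U$, a coordinate $\tau$ on $\Gamma$ centred at $t_0$, and coordinates $z_i$ as above near $\Phi(t_0,u_0)$. For $i\leq l$, the function $z_i\circ\Phi$ can vanish only along $\{\tau=0\}$. Therefore $z_i\circ\Phi=\tau^{a_i}h_i$, with $a_i\geq0$ and $h_i$ a unit. For $j\geq 1$, the function
$$
\partial_u^j\log(z_i\circ\Phi)=\partial_u^j\log h_i
$$
is then holomorphic near $(t_0,u_0)$. So are the functions $\partial_u^j(z_i\circ\Phi)$ and the coefficients of $P$. This proves the claim.

For each $u$, the line bundle $\Phi^*A^{-1}$ has negative degree on $\Gamma\times\{u\}$. Hence $\sigma=0$.
\end{proof}

In the algebraic setting, compactness of the parameter curve is not needed.

\begin{proposition}\label{moving}
Let $B$ be a smooth connected algebraic curve and $T$ an irreducible algebraic curve, neither assumed to be complete. Let $\varphi:T\times B\to X\setminus D$ be a morphism such that the maps $\varphi_t=\varphi(t,\cdot)$ are not all equal. Then every negative jet differential vanishes along $\varphi_t$, for all $t\in T$.
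\end{proposition}

\begin{proof}
After normalizing, we can write $T=\Gamma\setminus\Sigma$, with $\Gamma$ smooth projective and $\Sigma$ finite. The surface $\Gamma\times B$ is smooth and $X$ is projective, so $\varphi$ extends to a morphism outside finitely many points of $\Gamma\times B$.

Choose $t,t'\in T$ with $\varphi_t\neq\varphi_{t'}$. These two maps agree at only finitely many points of $B$. Consequently, there is a finite set $B_0\subset B$ such that Lemma \ref{discs} applies to $\Gamma\times U$ for every disc $U\subset B\setminus B_0$. This gives the vanishing on $B\setminus B_0$, and then on $B$ by continuity.
\end{proof}

\section{Rational curves on logarithmic pairs}\label{sec:log}

This section contains the proofs of Theorems A and B.

\subsection{Deformations with fixed boundary points}

We deform a rational curve while keeping fixed, on the source, the points which are sent to $D$. Their images are free to move along $D$.

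\begin{lemma}\label{bend}
Let $f$ be as in Theorem A, and put $B=\PP^1\setminus f^{-1}(D)$. There is an irreducible curve $T\subset\Hom(\PP^1,X)$ through $[f]$ such that $g(B)\subset X\setminus D$ for all $[g]\in T$.
\end{lemma}

\begin{proof}
By Mori's estimate (\cite{Mor79}, \cite[Theorem II.1.2]{Kol96}), some irreducible component $M$ of $\Hom(\PP^1,X)$ through $[f]$ satisfies
$$
\dim M\geq\chi(\PP^1,f^*T_X)=n-\deg f^*K_X .
$$
We give $M$ its reduced structure, and shrink it around $[f]$ so that none of its members maps $\PP^1$ into $D$.

Regard the divisor $Z=f^*D$ as a subscheme of $\PP^1$, of length $\delta=\deg f^*D$. Let $\mathrm{ev}:M\times Z\to X$ be the evaluation map and $p:M\times Z\to M$ the projection. As $p$ is finite and flat, the sheaf $p_*\mathrm{ev}^*\cO_X(D)$ is locally free of rank $\delta$. The equation of $D$ defines a section of this sheaf, whose zero locus is
$$
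M'=\{[g]\in M \;:\; g^*D\geq Z\}.
$$
This locus contains $[f]$, so
$$
\dim_{[f]}M'\geq\dim M-\delta\geq n-\deg f^*(K_X+D)\geq 1 .
$$
For $[g]\in M'$, the divisors $g^*D$ and $Z$ have the same degree, and hence are equal. Any irreducible curve $T\subset M'$ through $[f]$ has the required property.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem A]
Take $T$ and $B$ from Lemma \ref{bend}. Distinct points of $T$ give distinct maps on $B$. Proposition \ref{moving} therefore applies to the evaluation map $T\times B\to X\setminus D$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The degree of $K_{\PP^n}+D$ on a line is $d-n-1\leq n-1$. By Theorem A, all negative jet differentials vanish along every line not contained in $D$. We conclude with Remark \ref{closed}.
\end{proof}

The same proof applies to all rational curves of degree less than $n/(d-n-1)$ which are not contained in $D$.

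\begin{example}
Let $D\subset\PP^2$ be a smooth quartic. A general line meets $D$ in four points, and their $j$-invariant is a rational function on the dual plane. The lines in one level set of this function are all isomorphic as four-pointed curves. After a finite base change, they give the family of Lemma \ref{bend}.
\end{example}

\begin{example}\label{wronskian}
The strict inequality in Theorem A cannot be relaxed. Let $D$ be the union of $n+2$ hyperplanes $\{\ell_i=0\}$ in general position in $\PP^n$, so that $K_{\PP^n}+D=\cO(1)$. Consider Cartan's Wronskian
$$
P=\frac{\det\,(d^jx_i)_{0\leq i,j\leq n}}{\ell_0\cdots\ell_{n+1}} .
$$
Near any point, one of the linear forms, say $\ell_{n+1}$, does not vanish. There, $P$ is a constant multiple of $\ell_{n+1}^{-1}\det\,(d^j\ell_i/\ell_i)_{0\leq i,j\leq n}$. Hence $P$ is a section of $E_{n,n(n+1)/2}\Omega_{\PP^n}(\log D)\otimes\cO(-1)$. It does not vanish along a rational normal curve, on which $K_{\PP^n}+D$ has degree $n$.
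\end{example}

\section{Cyclic covers of projective spaces}\label{sec:cyclic}

We now work in the setting of Theorem C, with empty boundary. Write $d=re$, and let $F$ be an equation of the branch hypersurface. Then
$$
X=\{[x:w]\;:\;w^r=F(x)\}\subset\PP(1,\dots,1,e),
$$
and the covering map is $\pi([x:w])=[x]$. We have $K_X=\pi^*\cO((r-1)e-n-1)$. Put
$$
q=\Big\lfloor\frac{n-1}{r-1}\Big\rfloor .
$$
Since $K_X$ is ample, we have $e>q$, that is, $d>rq$. Our hypothesis is $d\leq 2n+q$.

\subsection{Multitangent lines}

Let $S$ be the algebraic set of all tuples $(a,b,Q,R)$, where $a,b\in\C^{n+1}$ are linearly independent and $Q,R\in\C[u]$ satisfy
$$
\deg Q\leq q,\qquad \deg R\leq d-rq,\qquad Q(0)=R(0)=1,
$$
and
\begin{equation}\label{contact}
F(a+ub)=Q(u)^rR(u).
\end{equation}
To $R$ we attach the smooth, possibly disconnected, curve
$$
B_R=\{(u,y)\in\C\times\C^*\;:\;y^r=R(u)\},
$$
on which $u$ is a local coordinate everywhere. Each $s=(a,b,Q,R)\in S$ defines a morphism
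$$
\varphi_s:B_R\longrightarrow X,\qquad (u,y)\longmapsto[\,a+ub:Q(u)y\,].
$$
It is an immersion, because $\pi\circ\varphi_s$ is one. Note that its source does not depend on $Q$.

We first show that these curves fill up $X$.

\begin{lemma}\label{cover}
Every point of $X\setminus\{w=0\}$ is of the form $\varphi_s(0,1)$ for some $s\in S$.
\end{lemma}

\begin{proof}
Such a point can be written $[a:1]$ with $F(a)=1$. By Euler's formula, $H=\ker dF_a$ is a hyperplane of $\C^{n+1}$ which does not contain $a$. Consider the triples $(b,Q_1,R_1)$, where $b\in H$ and $Q_1,R_1\in\C[v]$ are monic of degrees $q$ and $d-rq$, such that
\begin{equation}\label{monic}
F(va+b)=Q_1(v)^rR_1(v).
\end{equation}
Both sides are monic of degree $d$. So \eqref{monic} consists of $d$ equations in $n+q+(d-rq)$ unknowns. It has the solution $(0,v^q,v^{d-rq})$, and at this point the set of solutions has dimension at least
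$$
n-(r-1)q\geq 1 .
$$
On the other hand, this is the only solution with $b=0$. Hence there is a solution with $b\neq0$, and $a,b$ are then linearly independent. We take $Q(u)=u^qQ_1(1/u)$ and $R(u)=u^{d-rq}R_1(1/u)$.
\end{proof}

Next, we show that each of these maps moves with a fixed source.

\begin{lemma}\label{move}
Let $s_0=(a_0,b_0,Q_0,R)\in S$, and let $B$ be a connected component of $B_R$. There is an irreducible curve $T\subset S$ through $s_0$, on which $R$ is constant, such that the maps $\varphi_s|_B$ for $s\in T$ are not all equal.
\end{lemma}

\begin{proof}
Once $R$ is fixed, \eqref{contact} consists of $d+1$ equations in the $2n+2+q$ unknowns $(a,b,Q)$. At $s_0$, the set of solutions has dimension at least
$$
2n+q+1-d\geq 1 .
$$
Let $T$ be an irreducible curve through $s_0$ in this set.

Suppose that $s=(a,b,Q,R)\in T$ satisfies $\varphi_s|_B=\varphi_{s_0}|_B$. The parametrized lines $[a+ub]$ and $[a_0+ub_0]$ then coincide, so $(a,b)=c\,(a_0,b_0)$ for some $c\in\C^*$. Comparing the last coordinates gives $Q=c^eQ_0$, and $c^e=1$ because $Q(0)=Q_0(0)=1$. Thus only finitely many points of $T$ give the same map as $s_0$.
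\end{proof}

\subsection{Induced directed structures}\label{strong}

We recall the part of Demailly's condition which we need (see \cite{Dem97} and \cite{Dem15}). The Semple tower starts from $(X_0,V_0)=(X,T_X)$. The manifold $X_k$ is the bundle of lines in $V_{k-1}$, with tautological line bundle $\cO_{X_k}(-1)$. The subbundle $V_k\subset T_{X_k}$ consists of the vectors whose projection to $X_{k-1}$ lies in the tautological line. An immersed curve $g$ in $X$ has lifts $g_{[k]}$ to $X_k$. They are tangent to $V_k$ and lie in the open set of regular jets, and the derivative of $g_{[k-1]}$ is a section of $g_{[k]}^*\cO_{X_k}(-1)$.

Let $Z\subsetneq X_k$ be an irreducible subvariety which dominates $X$ and meets the set of regular jets. Assume that $W=T_Z\cap V_k$ has generic rank one. On a smooth projective model $\widehat Z\to Z$, restricting forms to $W$ defines a torsion-free quotient $K_W$ of $\Omega_{\widehat Z}$, of rank one. If $X$ is \emph{strongly of general type}, then $K_W\otimes\cO_{X_k}(p)$ is big for some model and some rational number $p\geq0$. Here bigness is measured on a smooth modification $\widetilde Z\to\widehat Z$ on which $K_W$, modulo torsion, pulls back to a line bundle.

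\begin{proposition}\label{notstrong}
The cyclic cover $X$ has a subvariety $Z\subsetneq X_k$ as above such that $K_W\otimes\cO_{X_k}(p)$ is not big, for any model and any $p\geq 0$.
\end{proposition}

\begin{proof}
Let $Y$ be the algebraic set of pairs $(s,\beta)$, with $s=(a,b,Q,R)\in S$ and $\beta\in B_R$. The lifts of the immersions $\varphi_s$ define morphisms
$$
\psi_k:Y\longrightarrow X_k,\qquad (s,\beta)\longmapsto(\varphi_s)_{[k]}(\beta).
$$
By Lemma \ref{cover}, some irreducible component $Y_0$ of $Y$ dominates $X$. A general point of $Y_0$ lies on no other component of $Y$. The irreducible surface $T\times B$ through such a point, given by Lemma \ref{move}, is therefore contained in $Y_0$.

Let $Z_k$ be the closure of $\psi_k(Y_0)$. The sequence $\dim Z_k$ is non-decreasing and bounded by $\dim Y_0$. Choose $k\geq1$ with $\dim Z_k=\dim Z_{k-1}$, and put $Z=Z_k$. This variety dominates $X$ and meets the set of regular jets. It differs from $X_k$ since $\dim X_k>\dim X_{k-1}$.

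At a general point of $Z$, the projection to $Z_{k-1}$ is \'etale, so it maps $W$ injectively into the tautological line. Moreover, $W$ contains the tangent line to a lifted curve. Hence $W$ has generic rank one, and is spanned by this tangent line.

Now let $\widetilde Z\to\widehat Z\to Z$ be as above. Denote by $K$ the resulting invertible quotient of the pull-back of $\Omega_{\widehat Z}$ to $\widetilde Z$. Suppose that $K\otimes\cO_{X_k}(p)$ is big. Then
\begin{equation}\label{kodaira}
N\big(K+p\,\cO_{X_k}(1)\big)\sim A+E
\end{equation}
for some integer $N>0$, with $A$ ample and $E$ effective on $\widetilde Z$.

Take a general point of $Y_0$ and a surface $T\times B\subset Y_0$ through it. Let $\Gamma$ be the smooth projective model of $T$. Then $\psi_k$ induces a rational map
$$
\Psi:\Gamma\times B\dashrightarrow\widetilde Z .
$$
Its image is not contained in $E$. It also meets the open set where $\widetilde Z\to Z$ is an isomorphism and $W$ has rank one. For general $\beta\in B$, the map $\Psi$ is a morphism near $\Gamma\times\{\beta\}$. Its restriction $\gamma:\Gamma\to\widetilde Z$ is non-constant by Lemma \ref{move}, and its image is not contained in $E$. Hence the right-hand side of \eqref{kodaira} has positive degree on $\gamma$.

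Differentiate in the variable $u$ the maps to $\widehat Z$ and to $X_{k-1}$ induced by $\Psi$. Contraction with the first derivative factors through $\Psi^*K$, and the second derivative lies in the tautological line. Indeed, both statements hold on a dense open set, and hence wherever $\Psi$ is defined. Neither derivative vanishes over $T$, since the $\varphi_s$ are immersions. We obtain non-zero morphisms
$$
\gamma^*K\longrightarrow\cO_\Gamma,\qquad \gamma^*\cO_{X_k}(1)\longrightarrow\cO_\Gamma .
$$
So the left-hand side of \eqref{kodaira} has non-positive degree on $\gamma$, a contradiction.
\end{proof}

\subsection{Proof of Theorem C}

Let $x\in X\setminus\{w=0\}$. By Lemma \ref{cover}, we have $x=\varphi_{s_0}(0,1)$ for some $s_0\in S$. Let $B$ be the component of the source of $\varphi_{s_0}$ which contains $(0,1)$. By Lemma \ref{move} and Proposition \ref{moving}, all negative jet differentials vanish along the immersion $\varphi_{s_0}|_B$. Thus $x\in\GG(X)$. As $\GG(X)$ is closed, it equals $X$. The second assertion follows from Proposition \ref{notstrong}. \qed

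\section{Double spaces}\label{sec:double}

Let $n\geq 5$, and let $\pi:X\to\PP^n$ be a double cover branched along a smooth hypersurface of degree $d=2e$, with $e\geq n+2$. Put $L=\pi^*\cO(1)$, so that $K_X=L^{e-n-1}$ is ample. The next two lemmas are classical (see \cite{Wav68} for the second), and we include their short proofs.

\begin{lemma}\label{topology}
The manifold $X$ is simply connected, $\Pic(X)=\Z L$, and $T_X$ is stable.
\end{lemma}

\begin{proof}
The branch hypersurface has dimension at least $4$, and it embeds as a smooth ample divisor in both $\PP^n$ and $X$. Applying the Lefschetz theorem to the two embeddings gives $\pi_1(X)=1$ and $H^2(X,\Z)=\Z\,c_1(L)$. It follows that $\Pic(X)=\Z L$.

By the theorem of Aubin and Yau, $X$ carries a K\"ahler--Einstein metric. Hence $T_X$ is an orthogonal direct sum of stable parallel subbundles \cite[Theorem V.8.3]{Kob87}. If there were several summands, de Rham's decomposition theorem would split the simply connected manifold $X$ as a product of two compact K\"ahler manifolds of positive dimension. This is impossible, since $b_2(X)=1$.
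\end{proof}

\begin{lemma}\label{deform}
Every small deformation of $X$ is a double cover of $\PP^n$ branched along a smooth hypersurface of degree $d$.
\end{lemma}

\begin{proof}
We have $\pi_*\cO_X=\cO\oplus\cO(-e)$, so that $H^2(X,\cO_X)=0$ and $H^1(X,L)=0$. By the first vanishing, $L$ extends to a line bundle $L'$ on any small deformation $X'$. By the second, the $n+1$ sections defining $\pi$ extend as well.

Ampleness and base point freeness are open conditions. These sections therefore define a finite morphism $X'\to\PP^n$, of degree $c_1(L)^n=2$. Its branch divisor is smooth because $X'$ is. If this divisor has degree $2e'$, then $K_{X'}=(L')^{e'-n-1}$. Comparing first Chern classes gives $e'=e$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Since $n\geq5$, there is an even integer $d$ with $2n+4\leq d\leq 3n-1$, for instance $d=2n+4$. Let $X$ be a smooth double cover of $\PP^n$ branched in degree $d$. By Lemma \ref{deform}, its small deformations are of the same kind. They satisfy the first property by Lemma \ref{topology}. They satisfy the second by Theorem C with $r=2$.
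\end{proof}

\end{document}
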